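\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Fits}{\{-1,1\}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\Noise}{\mathrm{N}}
\newcommand{\Ent}{\mathsf{S}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\parhead}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{Beating the $k^{\frac{q}{q-2}}$ Lower Bound for Locally Decodable Codes\\ at a Fixed Error Rate}
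\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(q,\delta,\eps)$-locally decodable code maps $k$ bits to $n$ bits so that, after any $\delta n$ errors, $q$ queries suffice to guess a chosen message bit with probability $\frac12+\eps$. The best known general lower bound is $n\ge\tilde\Omega(k^{\frac{q}{q-2}})$, and its exponent is the same for all $\delta$ and $\eps$.

We improve this bound by a polynomial factor whenever $2\eps>(1-2\delta)^q$, that is, whenever the decoder is more reliable than a parity of $q$ noisy bits. For fixed $\delta$ and $\eps$, this covers all but finitely many $q$. As $q$ grows we obtain $n\ge k^{1+\frac{2-o(1)}{\theta q}}$, where $\theta=1-2\sqrt{\delta(1-\delta)}$. For linear codes we also obtain $n\ge k^{1+\frac{4-o(1)}{q}}$, however small $\delta$ is. For the remaining parameters we do not improve the exponent, but we replace the factor $\eps^{-6-2/q}\delta^{-2-2/q}$ in the bound of Janzer and Manohar by $\eps^{-8/q}\delta^{-2/q}$, with a leading constant that does not depend on $q$.
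\end{abstract}

\section{Introduction}

A binary code $\Code$ with message length $k$ and blocklength $n$ is a \emph{$(q,\delta,\eps)$-locally decodable code} (LDC) if it has a randomized decoder with the following guarantee. Given an index $i$ and a word that differs from $\Code(b)$ in at most $\delta n$ positions, the decoder reads at most $q$ bits of the word and outputs $b_i$ with probability at least $\frac12+\eps$. Katz and Trevisan~\cite{KT00} introduced this definition and showed that for constant $q$, the blocklength must be superlinear in $k$.

For $q=2$, the optimal blocklength is $2^{\Theta(k)}$~\cite{KW04,GKST06}. For $q\ge3$ it is far from understood. Matching vector codes~\cite{Yek08,Efr12} have subexponential length, and a recent construction achieves $n=\exp(\exp(O((\log\log k)^2)))$ with three queries~\cite{BPP26}. In the other direction, Kerenidis and de Wolf~\cite{KW04} proved $n\ge\tilde\Omega(k^{\frac q{q-2}})$ for even $q$. The same bound was proved for $q=3$ by Alrabiah, Guruswami, Kothari and Manohar~\cite{AGKM23}, and then for all odd $q$ by Janzer and Manohar~\cite{JM25} and by Basu, Hsieh, Kothari and Lin~\cite{BHKL25}. The main theorem of~\cite{JM25} states that for odd $q\ge3$,
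\begin{equation}\label{eq:JM}
k\le O_q\bigl(n^{1-\frac2q}\,\eps^{-6-\frac2q}\,\delta^{-2-\frac2q}\log n\bigr).
\end{equation}

Thus, if we fix the error rate and the success probability, say $\delta=\frac1{10}$ and $\frac12+\eps=\frac23$, the known bound for large $q$ is $n\ge k^{1+\frac{2+o(1)}q}$. To our knowledge, the constant $2$ has not been improved since~\cite{KW04}. We improve it for every $\delta$ and $\eps$. Throughout, we write
\[
\theta(\delta):=1-2\sqrt{\delta(1-\delta)}
\]
and assume that $\delta\le\frac14$. A code that tolerates more errors also satisfies the definition with $\delta=\frac14$.

\begin{mtheorem}\label{thm:general}
Let $\Code$ be a binary $(q,\delta,\eps)$-LDC with $q\ge2$. The code may be nonlinear and the decoder may be adaptive.
\begin{enumerate}[(1)]
\item With an absolute implied constant,
\[
k\le O\bigl(n^{1-\frac2t}\,\eps^{-\frac8t}\,\delta^{-\frac2t}\log n\bigr),
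\qquad\text{where}\quad
t=\min\Bigl\{q,\ \bigl\lceil\theta(\delta)\,q+2\sqrt{q\ln(2/\eps)}\,\bigr\rceil\Bigr\}.
\]
\item If $q\ge3$ and $2\eps>(1-2\delta)^q$, then $k\le O_{q,\delta,\eps}\bigl(n^{1-\frac2{q-1}}\log n\bigr)$.
\end{enumerate}
\end{mtheorem}

Since $t\le q$, Item~(1) implies~\eqref{eq:JM} for all parameters, with a better dependence on each of $q$, $\delta$ and $\eps$. For linear codes we gain a further factor of $2$, and this gain does not fade as $\delta\to0$.

\begin{mtheorem}\label{thm:linear}
Let $\Code$ be a binary linear $(q,\delta,\eps)$-LDC and let $t\ge2$ be an integer. Then $k\le O_{q,\delta,\eps}(n^{1-\frac2t}\log n)$ in each of the following cases.
\begin{enumerate}[(1)]
\item $2\eps>(1-2\delta)^{2t+2-q}$. This holds whenever $t\ge\frac q2+\frac1{4\delta}\ln\frac1{2\eps}$.
\item The decoder is nonadaptive and $t\ge\frac12\theta(\delta)\,q+2\sqrt{q\ln(1/\eps)/\delta}$.
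\end{enumerate}
\end{mtheorem}

For fixed $\delta,\eps$ and a large constant $q$, these results take the form $n\ge\Omega(k^{1+\frac{c-o(1)}q})$, where $o(1)\to0$ as $q\to\infty$ and $c$ is as follows.
\begin{center}
\begin{tabular}{llcc}
\hline
Codes & Source & $c$ & $c$ at $\delta=\frac1{10}$\\
\hline
all & \cite{KW04,JM25,BHKL25} & $2$ & $2$\\
all & Theorem~\ref{thm:general}(1) & $2/\theta(\delta)$ & $5$\\
linear & Theorem~\ref{thm:linear}(1) & $4$ & $4$\\
linear, nonadaptive decoder & Theorem~\ref{thm:linear}(2) & $4/\theta(\delta)$ & $10$\\
\hline
\end{tabular}
\end{center}
The gain is also visible for small $q$. With $\delta=\frac1{10}$ and success probability $\frac23$, Theorem~\ref{thm:general}(2) applies to every $q\ge5$. For $q=5$ it gives $n\ge\tilde\Omega(k^2)$ in place of $\tilde\Omega(k^{5/3})$. With the same parameters, linear codes satisfy $n\ge\tilde\Omega(k^{\frac{q+3}{q-1}})$ for every odd $q\ge5$.

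\parhead{What we do not prove.}
We do not improve the exponent when $2\eps\le(1-2\delta)^q$. A parity decoder whose queries are individually uniform already achieves $2\eps=1-2q\delta$, and for small $q\delta$ this is within $O(q^2\delta^2)$ of our threshold. An improvement for all parameters would have to apply to such decoders, and this remains open. We also do not know whether the extra factor of $2$ in Theorem~\ref{thm:linear} holds for nonlinear codes.

\parhead{Related work and sources of the ideas.}
The closest earlier result is that of G\'al and Mills~\cite{GM12}. They showed that $3$-query codes with success probability slightly above $1-3\delta$ have exponential length, which is essentially the case $q=3$ of Theorem~\ref{thm:general}(2). They also proved bounds for larger $q$ under assumptions on the decoder.

The function $\theta$ comes from van Dam's \emph{approximate} oracle interrogation algorithm~\cite{vD98}, of which Lemma~\ref{lem:kernel} is a Fourier-analytic form. The version of that algorithm which recovers all the bits was applied to LDCs in~\cite{KW04}. Theorem~\ref{thm:linear}(1) uses the averaging argument behind the Plotkin bound. Theorem~\ref{thm:linear}(2) is related to the spectral proofs of the first linear programming bound~\cite{FT05,NS09}.

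In Section~\ref{sec:smooth}, the use of quantum entropy follows~\cite{Nay99,KW04}, and passing to a subcode is in the spirit of Aaronson's postselection argument~\cite{Aar05}. For odd degree we use the Cauchy--Schwarz step of~\cite{AGKM23}, together with the heavy-set thresholds and the uneven splitting of~\cite{JM25}.

\section{Proof Overview}

The proofs of the $k^{\frac q{q-2}}$ bound begin by replacing the decoder with a parity of $q$ bits. This step uses the error tolerance only to make sure that no position is read too often. We spend a small part of the error budget on that purpose, and use the rest to lower the degree.

\subsection{Trading noise for degree}
The decoder still works if we flip each bit independently with a probability $\gamma$ slightly below $\delta$. For example, we could answer each query by a coin toss with probability $2\gamma$, which leaves about $(1-2\gamma)q$ real queries.

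One can do much better. The density of the noise on the $q$ answers is a square $\psi^2$, and the Fourier weight of $\psi$ is concentrated near level $\frac12\theta(\gamma)q$. After truncating $\psi$, we obtain almost the same noise with a density of degree about $\theta(\gamma)q$. The expected output of the decoder under this noise is then a polynomial of that degree in the received word.

For a linear code, we can reach the degree of $\psi$ rather than that of $\psi^2$. Let $g(a)$ be the correlation between $b_i$ and the event that the noisy answers equal $a$. By linearity, translating $a$ by the codeword of $b$ multiplies $g(a)$ by $b_i$. The signed square root $\sgn(g)\sqrt{|g|}$ inherits this symmetry, so every set in its Fourier support is a parity that computes $b_i$ exactly. We show that the average size of these sets is at most about $\frac12\theta(\gamma)q$.

\subsection{From polynomials to a lower bound}
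It remains to bound $k$ when each $b_i$ is the sign of a degree-$t$ polynomial $P_i$ in which no variable carries much weight. As in~\cite{AGKM23,JM25}, we lift a codeword $x$ to the vector of its monomials $x_S$, where $S$ is a sparse set, and represent polynomials by Kikuchi matrices. We do not prune these matrices or bound their norms. Instead, a second moment calculation shows that the lifted codeword is an \emph{approximate eigenvector}, with eigenvalue $P_i(x)$.

The lifted codewords have small von Neumann entropy. From this we deduce that there is a set of $2^{k/2}$ messages on which every approximate eigenvalue, of every symmetric matrix, is nearly constant. This contradicts the fact that the $P_i$ determine the message. In this argument a small margin can be offset by making $S$ slightly denser, which is why the dependence on $\eps$ and $\delta$ improves.

\parhead{Roadmap.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:main} derives both theorems from three lemmas and the bound for polynomials. Section~\ref{sec:short} treats linear codes, and Section~\ref{sec:smooth} proves the bound for polynomials.

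\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation}
Bits take values in $\Fits$. We write $x\cdot y$ for the coordinatewise product, $x|_Q$ for the restriction of $x$ to $Q$, and $x_S:=\prod_{j\in S}x_j$. The Fourier expansion of a function $g$ is $\sum_S\hat g(S)x_S$. The binary entropy $h(p)$ and the binary relative entropy $\KL(p\|p')$ are measured in nats, so that $h(p)\le p\ln(e/p)$. The notation $O(\cdot)$ without subscripts hides an absolute constant.

For a noise rate $\gamma\in[0,\frac12)$, let $\Noise_\gamma f(y):=\E f(y\cdot z)$, where the $z_j$ are independent and equal to $-1$ with probability $\gamma$. The density of $q$ such bits with respect to the uniform distribution is
\[
\nu_\gamma(z):=\prod_{r=1}^q\bigl(1+(1-2\gamma)z_r\bigr).
\]

\subsection{Locally decodable codes}
We assume that $q\le n$, as our bounds are trivial otherwise. A \emph{$q$-query tree} is a decision tree that reads exactly $q$ distinct positions on every path. Its leaves are indexed by answer strings $a\in\Fits^q$. The leaf $a$ has a tuple $Q(a)$ of queried positions and an output $o(a)\in\Fits$. The tree is \emph{nonadaptive} if $Q(a)$ does not depend on $a$. A tree with fewer queries can be padded to this form.

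\begin{definition}[Locally decodable code]
A map $\Code\colon\Fits^k\to\Fits^n$ is a $(q,\delta,\eps)$-LDC if for each $i\in[k]$ there is a distribution over $q$-query trees whose expected output $f_i$ satisfies $b_if_i(y)\ge2\eps$ for all $b$ and all $y$ within Hamming distance $\delta n$ of $\Code(b)$. A map $\Code$ is \emph{linear} if $\Code(b\cdot b')=\Code(b)\cdot\Code(b')$ for all $b,b'$.
\end{definition}

An LDC is injective, so $k\le n$.

\begin{fact}\label{fact:noise}
Let $0\le\gamma<\delta$ and $\xi=(\delta-\gamma)/2$. If $y$ is within distance $\xi n$ of $\Code(b)$, then $b_i\,\Noise_\gamma f_i(y)\ge2\eps-\frac{2\gamma}{\xi^2n}$.
\end{fact}
\begin{proof}
By Chebyshev's inequality, the noise flips more than $(\gamma+\xi)n$ bits with probability at most $\gamma/(\xi^2n)$. Otherwise, the noisy word is within distance $\delta n$ of $\Code(b)$.
\end{proof}

\subsection{Entropy inequalities}
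A \emph{density matrix} $\Sigma$ is a positive semidefinite matrix of trace $1$. Its von Neumann entropy is $\Ent(\Sigma):=-\tr(\Sigma\ln\Sigma)\ge0$.

\begin{fact}[{\cite[Theorems 11.9 and 12.1]{NC00}}]\label{fact:entropy}
Let $\Sigma$ be a density matrix.
\begin{enumerate}[(1)]
\item $\Ent(\Sigma)$ is at most the Shannon entropy of the diagonal of $\Sigma$.
\item Suppose that $\Sigma=\pi\Sigma'+(1-\pi)\Sigma''$ for density matrices $\Sigma',\Sigma''$ and $\pi\in(0,1)$. Then every orthogonal projection $\Pi$ satisfies
\[
\pi\,\KL\bigl(\tr\Pi\Sigma'\,\|\,\tr\Pi\Sigma\bigr)\le\Ent(\Sigma)-\pi\Ent(\Sigma')-(1-\pi)\Ent(\Sigma'').
\]
\end{enumerate}
\end{fact}
Item~(2) is Holevo's bound for the measurement $\{\Pi,I-\Pi\}$, with one of the two nonnegative terms of the mutual information dropped.

\section{Proofs of Theorems~\ref{thm:general} and~\ref{thm:linear}}\label{sec:main}

Both proofs convert the decoder into polynomials of the following kind.

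\begin{definition}[Smooth polynomial]
Let $P(x)=\sum_Cc_Cx_C$. The \emph{load} of a position $j$ is $\sum_{C\ni j}|c_C|$. We call $P$ \emph{$M$-smooth} if $\sum_C|c_C|\le1$ and every position has load at most $1/M$.
\end{definition}

\begin{theorem}[Codes decoded by smooth polynomials]\label{thm:smooth}
Let $t\ge2$ be an integer and let $\Code\colon\Fits^k\to\Fits^n$. Suppose that $P_1,\dots,P_k$ are $M$-smooth polynomials of degree at most $t$ with $b_iP_i(\Code(b))\ge\eta>0$ for all $b$ and $i$. Then
\[
k\le O\bigl(n\kappa\ln(e/\kappa)\bigr),\qquad\text{where }\kappa=\min\{1,(\eta^4M)^{-2/t}\}.
\]
In particular, if $M\le n$ then $k\le O(n(\eta^4M)^{-2/t}\log n)$.
\end{theorem}

For general codes, the polynomials come from the next two lemmas. Expectations over $\Fits^q$ are taken with respect to the uniform distribution.

\begin{lemma}[Polynomials from low-degree noise]\label{lem:poly}
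Let $\Code$ be a $(q,\delta,\eps)$-LDC, let $0\le\gamma<\delta$, and let $\xi=(\delta-\gamma)/2$. Let $K\colon\Fits^q\to\R$ have degree at most $t$ and Fourier coefficients in $[-1,1]$. Then there are $(\xi n/q)$-smooth polynomials $P_1,\dots,P_k$ of degree at most $t$ such that for all $b$ and $i$,
\[
b_iP_i(\Code(b))\ge2^{-q}\Bigl(2\eps-\E|K-\nu_\gamma|-\frac{2\gamma}{\xi^2n}\Bigr).
\]
\end{lemma}

\begin{lemma}[Low-degree noise, after~\cite{vD98}]\label{lem:kernel}
Let $s\ge0$ and let $m\ge0$ be an integer with $m+1\ge\frac12\theta(\gamma)q+s$. Then there is $K\colon\Fits^q\to\R$ of degree at most $2m$, with Fourier coefficients in $[-1,1]$, such that $\E|K-\nu_\gamma|\le2e^{-s^2/q}$.
\end{lemma}

For a linear map $\Code$, we call $S\subseteq[n]$ a \emph{decoding set} for $i$ if $\Code(b)_S=b_i$ for all $b$.

\begin{lemma}[Short decoding sets]\label{lem:short}
Let $\Code'\colon\Fits^k\to\Fits^n$ be linear, not necessarily injective. Let $i\in[k]$, $\gamma\in(0,\frac12)$ and $\eps\in(0,1)$. Let $f$ be computed by a $q$-query tree, and put $\omega:=\E_b[b_i\,\Noise_\gamma f(\Code'(b))]$, where $b$ is uniform.
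\begin{enumerate}[(1)]
\item If every decoding set for $i$ has size at least $\ell$, then $\omega\le(1-2\gamma)^{2\ell-q}$.
\item If the tree is nonadaptive and $\omega\ge\eps$, then some decoding set for $i$ has size at most $\frac12\theta(\gamma)q+2\sqrt{q\ln(1/\eps)/\gamma}$.
\end{enumerate}
\end{lemma}

We prove Lemmas~\ref{lem:poly} and~\ref{lem:kernel} in Section~\ref{sec:noise}, Lemma~\ref{lem:short} in Section~\ref{sec:short}, and Theorem~\ref{thm:smooth} in Section~\ref{sec:smooth}. First we deduce the main results.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
(1) We have $t\ge2$, and also $t\ge q/8$ because $\theta(\delta)\ge\theta(\frac14)>\frac18$. If $\eps\delta n<16q^2$, then $(\eps^4\delta n)^{-2/t}\ge(16q^2)^{-16/q}=\Omega(1)$, and the claim follows from $k\le n$. So assume that $\eps\delta n\ge16q^2$.

If $t=q$, apply Lemma~\ref{lem:poly} with $\gamma=0$ and $K=\nu_0$. If $t<q$, take $\gamma=(1-\frac1q)\delta$. Then $\xi=\frac\delta{2q}$, and so $\frac{2\gamma}{\xi^2n}\le\frac{8q^2}{\delta n}\le\frac\eps2$. Moreover $\sqrt{\gamma(1-\gamma)}\ge(1-\frac1q)\sqrt{\delta(1-\delta)}$, which gives $\theta(\gamma)q\le\theta(\delta)q+1$. Hence $m=\lfloor t/2\rfloor$ satisfies
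\[
m+1\ge\tfrac{t+1}2\ge\tfrac12\theta(\gamma)q+\sqrt{q\ln(2/\eps)}.
\]
Lemma~\ref{lem:kernel} provides $K$ of degree at most $t$ with $\E|K-\nu_\gamma|\le\eps$, and we apply Lemma~\ref{lem:poly} to it.

In both cases, the hypotheses of Theorem~\ref{thm:smooth} hold with $\eta=2^{-q-1}\eps$ and $M=\delta n/(2q^2)$. Therefore
\[
k\le O\bigl((2^{4q+5}q^2)^{2/t}\cdot n(\eps^4\delta n)^{-2/t}\log n\bigr),
\]
and the first factor is $O(1)$ because $t\ge q/8$.

(2) Fix $\gamma\in(0,\delta)$ with $(1-2\gamma)^q<2\eps$. Let $K$ be $\nu_\gamma$ with its top Fourier coefficient deleted. Then $K$ has degree at most $q-1$ and $\E|K-\nu_\gamma|=(1-2\gamma)^q$. For large $n$, Lemma~\ref{lem:poly} gives polynomials with $\eta=\Omega_{q,\delta,\eps}(1)$ and $M=\Omega_{q,\delta,\eps}(n)$. Now apply Theorem~\ref{thm:smooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
By Theorem~\ref{thm:general}(1), we may assume that $t\le q$. By continuity, there is $\gamma\in(0,\delta)$ such that $(1-2\gamma)^{2t+2-q}<2\eps$ in case~(1), and $\frac12\theta(\gamma)q+2\sqrt{q\ln(1/\eps)/\gamma}<t+1$ in case~(2). Let $\xi=(\delta-\gamma)/2$. We may assume that $n$ is large in terms of $q,\delta,\eps$.

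Fix $i$, and let $H_i$ be a maximal family of disjoint decoding sets for $i$ of size at most $t$. We claim that $|H_i|>\xi n/t$. If not, the union $J$ of these sets has size at most $\xi n$. Let $\Code'$ be the linear map obtained from $\Code$ by setting the positions in $J$ to $1$. If $S$ is a decoding set for $i$ in $\Code'$, then $S\setminus J$ is one in $\Code$, so $|S|\ge t+1$ by maximality. On the other hand, by Fact~\ref{fact:noise} and averaging, some tree $f$ used by the decoder satisfies
\[
\E_b[b_i\,\Noise_\gamma f(\Code'(b))]\ge2\eps-\frac{2\gamma}{\xi^2n}.
\]
For large $n$, this contradicts the corresponding item of Lemma~\ref{lem:short}.

The polynomial $P_i(x)=|H_i|^{-1}\sum_{S\in H_i}x_S$ is therefore $(\xi n/t)$-smooth, and $P_i(\Code(b))=b_i$. Theorem~\ref{thm:smooth} completes the proof.
\end{proof}

\subsection{Low-degree noise: proofs of Lemmas~\ref{lem:poly} and~\ref{lem:kernel}}\label{sec:noise}

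\begin{proof}[Proof of Lemma~\ref{lem:poly}]
On a noisy copy of $y$, a tree reaches the leaf $a$ with probability $2^{-q}\nu_\gamma(a\cdot y|_{Q(a)})$. Hence
\[
\Noise_\gamma f_i(y)=\E_{\text{tree}}\,\E_a\bigl[o(a)\,\nu_\gamma(a\cdot y|_{Q(a)})\bigr].
\]
Define $g_i(y)$ by the same formula, with $K$ in place of $\nu_\gamma$. For a fixed tree and a fixed $y$, the map $a\mapsto a\cdot y|_{Q(a)}$ is a bijection of $\Fits^q$, since it multiplies $a_r$ by a sign that depends only on $a_1,\dots,a_{r-1}$. Thus $|g_i(y)-\Noise_\gamma f_i(y)|\le\E|K-\nu_\gamma|$ for every $y$.

The polynomial $2^{-q}g_i$ has degree at most $\min\{t,q\}$, and the absolute values of its coefficients sum to at most $1$. Its loads therefore sum to at most $q$, so at most $\xi n$ positions have load above $q/(\xi n)$. Let $P_i$ be obtained by substituting $1$ for these variables. This increases neither the total weight nor any remaining load, so $P_i$ is $(\xi n/q)$-smooth. Finally, $P_i(\Code(b))=2^{-q}g_i(y)$ for some $y$ within distance $\xi n$ of $\Code(b)$, and Fact~\ref{fact:noise} gives the stated margin.
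\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
Let $\beta=\frac12\theta(\gamma)$, so that $2\sqrt{\beta(1-\beta)}=1-2\gamma$. Then $\nu_\gamma=\psi^2$, where
\[
\psi(z)=\prod_{r=1}^q\bigl(\sqrt{1-\beta}+\sqrt\beta\,z_r\bigr).
\]
Let $\psi_m$ be the part of $\psi$ of degree at most $m$, and let $K=\psi_m^2$. Then $|\hat K(S)|\le\E\psi_m^2\le\E\psi^2=1$. By Parseval's identity and Hoeffding's inequality,
\[
\E(\psi-\psi_m)^2=\Pr[\mathrm{Bin}(q,\beta)\ge m+1]\le e^{-2s^2/q}.
\]
Since $\E(\psi+\psi_m)^2\le4$, the Cauchy--Schwarz inequality gives $\E|\psi^2-\psi_m^2|\le2e^{-s^2/q}$.
\end{proof}

\section{Finding Short Decoding Sets}\label{sec:short}

In this section we prove Lemma~\ref{lem:short}. Let $b$ be uniform, let $x=\Code'(b)$, and let $y$ be a copy of $x$ with noise of rate $\gamma$. Put $\rho=1-2\gamma$. Each $x_S$ is a character of $b$. Thus $\E[b_ix_S]=0$ unless $S$ is a decoding set, and $\E[x_S]=0$ unless $x_S$ is identically $1$.

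\begin{proof}[Proof of Item (1)]
Fix a leaf $a$ with query set $Q$, and let $E$ be the event that $y|_Q=a$. These events partition the probability space, so it suffices to show that $|\E[b_i\one_E]|\le\rho^{2\ell-q}\Pr[E]$. If $Q$ contains no decoding set, then expanding $\one_E$ in characters shows that $\E[b_i\one_E]=0$.

Otherwise, the decoding sets contained in $Q$ form an affine subspace of $\mathbb F_2^Q$. Let $S_0$ be one of them, and let $U$ be the intersection of all of them. Each position of $Q\setminus U$ lies in none of these sets or in exactly half of them. Their average size is therefore at most $|U|+\frac12(q-|U|)$, and so $|U|\ge2\ell-q$.

If $S\subseteq Q$ and $x_S$ is identically $1$, then the symmetric difference of $S$ and $S_0$ is a decoding set, so $S\cap U=\emptyset$. Hence $\E[x_S]=0$ for every $S\subseteq Q$ that meets $U$. This means that $x|_U$ is uniform and independent of $x|_{Q\setminus U}$. Writing $b_i=x_U\,x_{S_0\setminus U}$, we obtain
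\[
|\E[b_i\one_E]|=(\rho/2)^{|U|}\,\bigl|\E\bigl[x_{S_0\setminus U}\,\one[y|_{Q\setminus U}=a|_{Q\setminus U}]\bigr]\bigr|\le\rho^{|U|}\Pr[E].\qedhere
\]
\end{proof}

Item~(2) uses the following two-point inequality.

\begin{claim}\label{claim:twopoint}
Let $u,v\in\R$, $s=|u|+|v|$ and $s'=\max\{|u+v|,|u-v|/\rho\}$. Then
\[
2\sgn(uv)\sqrt{|uv|}\ge s\sqrt{1-\rho^2}-(s'-s)/\gamma.
\]
\end{claim}
\begin{proof}
By homogeneity, assume that $s=1$. If $uv\le0$, then $s'=1/\rho$. The right side is then $\sqrt{1-\rho^2}-2/\rho\le-1$, while the left side is at least $-1$.

If $uv\ge0$, put $d=|u-v|\in[0,1]$. The left side is $\sqrt{1-d^2}$, and $s'=\max\{1,d/\rho\}$. The inequality is clear for $d\le\rho$. For $d\in[\rho,1]$, the left side is concave in $d$, the right side is affine, and both endpoints have been checked.
\end{proof}

\begin{proof}[Proof of Item (2)]
Identify the query set with $[q]$. It contains a decoding set, since $\omega>0$. Let $\zeta=\sqrt{\gamma\ln(1/\eps)/q}$. If $\zeta>1$, the claimed bound exceeds $q$, so assume that $\zeta\le1$.

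For $I\subseteq[q]$, let $y^I$ be $x|_{[q]}$ with noise applied only to the positions in $I$, and define
\[
g_I(a):=\E\bigl[b_i\one[y^I=a]\bigr],\qquad\norm{g_I}_1:=\sum_a|g_I(a)|.
\]
Then $\norm{g_I}_1\le1$ and $\norm{g_{[q]}}_1\ge\omega\ge\eps$. Choose $I$ to maximize $e^{\zeta|I|}\norm{g_I}_1$. Comparing $I$ with $[q]$ and with $I\setminus\{j\}$, and using $e^\zeta\le1+2\zeta$, we get
\begin{equation}\label{eq:choiceI}
q-|I|\le\frac{\ln(1/\eps)}\zeta,\qquad\norm{g_{I\setminus\{j\}}}_1\le(1+2\zeta)\norm{g_I}_1\quad\text{for all }j\in I.
\end{equation}

Let $\phi=\sgn(g_I)\sqrt{|g_I|/\norm{g_I}_1}$, so that $\sum_a\phi(a)^2=1$. Linearity gives $g_I(a\cdot\Code'(b')|_{[q]})=b'_i\,g_I(a)$ for every message $b'$. The same identity then holds for $\phi$, so $\hat\phi(S)=0$ unless $S$ is a decoding set. Draw $S$ with probability proportional to $\hat\phi(S)^2$. If $a^j$ denotes $a$ with its $j$th bit flipped, then
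\[
\Pr[j\in S]=\frac{1-\alpha_j}2,\qquad\text{where }\alpha_j=\sum_a\phi(a)\phi(a^j).
\]

Fix $j\in I$. Suppose that $g_I$ takes the values $u,v$ on the pair $\{a,a^j\}$. The values of $g_{I\setminus\{j\}}$ on this pair have sum $u+v$ and difference $(u-v)/\rho$, so their absolute values add up to the quantity $s'$ of Claim~\ref{claim:twopoint}. Summing the claim over all pairs and using~\eqref{eq:choiceI} yields
\[
\alpha_j\ge\sqrt{1-\rho^2}-2\zeta/\gamma=1-\theta(\gamma)-2\zeta/\gamma.
\]
For $j\notin I$ we use $\Pr[j\in S]\le1$. Altogether,
\[
\E|S|\le\tfrac12\theta(\gamma)q+\frac{q\zeta}\gamma+\frac{\ln(1/\eps)}\zeta=\tfrac12\theta(\gamma)q+2\sqrt{q\ln(1/\eps)/\gamma}.\qedhere
\]
\end{proof}

\section{Bounding Codes Decoded by Smooth Polynomials}\label{sec:smooth}

In this section we prove Theorem~\ref{thm:smooth}. We begin by stating the two tools.

Let $V$ be a finite set of variables, each with a \emph{density} $p_v\in(0,\frac12]$, and write $p_T=\prod_{v\in T}p_v$. Let $\mu$ be the distribution on subsets of $V$ that includes each $v$ independently with probability $p_v$. The \emph{lift} of an assignment $y\in\Fits^V$ is the unit vector $z_y$ with entries $z_y(S)=\sqrt{\mu(S)}\,y_S$ for $S\subseteq V$.

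\begin{definition}[Spread polynomial]
A \emph{split polynomial} is an expression $F(y)=\sum_\tau c_\tau\,y_{L_\tau}y_{R_\tau}$ with $\sum_\tau|c_\tau|\le1$, in which the two \emph{sides} $L_\tau,R_\tau\subseteq V$ of each term are disjoint and have size at most $t$. Terms may repeat. For $T\subseteq V$, let
\[
W(T):=\sum_{\tau:\,T\subseteq L_\tau\cup R_\tau}|c_\tau|.
\]
We call $F$ \emph{$D$-spread} if $W(T)\le p_T/D$ for every nonempty $T$ that is contained in a side of some term.
\end{definition}

\begin{lemma}[Approximate eigenvectors]\label{lem:eigen}
If $F$ is $D$-spread, then there is a symmetric matrix $A$ such that $\norm{Az_y-F(y)z_y}_2^2\le2^{2t+1}/D$ for all $y\in\Fits^V$.
\end{lemma}

\begin{lemma}[Regular subcode]\label{lem:subcode}
Let $(z_b)_{b\in\Fits^k}$ be real unit vectors with $\Ent(\E_b\,z_bz_b^\top)\le k/300$. Then there is a set $B\subseteq\Fits^k$ of size at least $2^{k/2}$ with the following property. Suppose that $A$ is symmetric, $F\colon B\to\R$, $\sigma>0$, and $\norm{Az_b-F(b)z_b}_2\le\sigma$ for all $b\in B$. Then $\E_{b\in B}|F(b)-F_0|\le16\sigma$, where $F_0$ is a median of $F$.
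\end{lemma}

The set $B$ does not depend on $A$ or $F$, so these may be chosen after $B$. We prove the two lemmas in Sections~\ref{sec:eigen} and~\ref{sec:subcode}.

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Write $P_i=\sum_Cc_{i,C}x_C$, and note that $\eta\le1$. Let $\Gamma$ be a large absolute constant, and set
\[
m=\lfloor t/2\rfloor,\qquad p=\Gamma\kappa,\qquad D=Mp^{t/2}.
\]
The map $\Code$ is injective, so $k\le n$, and we are done if $p>\frac14$. Otherwise $\kappa<1$, and so $D=\Gamma^{t/2}\eta^{-4}$. It suffices to derive a contradiction from the assumption that $k\ge\Gamma np\ln(e/p)$.

\parhead{Step 1: heavy sets and the choice of variables.}
For $T\subseteq[n]$, let $w(T)=\frac1k\sum_i\sum_{C\supseteq T}|c_{i,C}|$. If $t$ is odd, call $T$ \emph{heavy} if
\[
1\le|T|\le m+1\qquad\text{and}\qquad w(T)>4^tp^{|T|-\frac32}/n.
\]
If $t$ is even, no set is heavy. Since $\sum_Tw(T)\le2^t$, we have $\sum_{T\text{ heavy}}p^{|T|-\frac12}\le2^{-t}np$.

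The set $V$ consists of the following variables, whose values are determined by the message $b$:
\begin{itemize}
\item for each $j\in[n]$, two variables $x_j,x'_j$ with value $\Code(b)_j$ and density $p$;
\item for each heavy $T$, a new variable with value $\Code(b)_T$ and density $p^{|T|-\frac12}$;
\item for each $i\in[k]$, a variable with value $b_i$ and density $p_0:=10^{-4}$.
\end{itemize}
Let $z_b$ be the lift of this assignment. The diagonal of $z_bz_b^\top$ is $\mu$ for every $b$. By Fact~\ref{fact:entropy}(1),
\[
\Ent(\E_b\,z_bz_b^\top)\le\sum_{v\in V}h(p_v)\le(2+t2^{-t})\,np\ln(e/p)+\frac k{600}\le\frac k{300}.
\]

\parhead{Step 2: passing to a subcode.}
Let $B$ be given by Lemma~\ref{lem:subcode}. From now on, $b$ is uniform in $B$ and $x=\Code(b)$. Let $\bar b_i=\E b_i$ and $\tilde b_i=(b_i-\bar b_i)/2$. Subadditivity of entropy and Pinsker's inequality give
\[
\tfrac k2\ln2\le\ln|B|\le\sum_i\bigl(\ln2-\tfrac12\bar b_i^2\bigr),
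\]
so $\frac1k\sum_i\bar b_i^2\le\ln2<\frac34$. Since $\tilde b_i=|\tilde b_i|b_i$ and $\E|\tilde b_i|=(1-\bar b_i^2)/2$, it follows that
\begin{equation}\label{eq:lower}
\frac1k\sum_i\E[\tilde b_iP_i(x)]\ge\frac\eta8.
\end{equation}

Let $D'=4^{-t}p_0D$ and $\sigma=10^{-4}\eta^2$. Since $t\ge2$, a large absolute constant $\Gamma$ ensures that
\[
2^{2t+1}/D'=2p_0^{-1}(256/\Gamma)^{t/2}\eta^4\le\sigma^2.
\]
Each $\tilde b_i$ has mean $0$ and lies in $[-1,1]$. Lemmas~\ref{lem:eigen} and~\ref{lem:subcode} therefore give
\begin{equation}\label{eq:upper}
|\E[\tilde b_iF]|\le16\sigma\qquad\text{for every $i$ and every $D'$-spread $F$.}
\end{equation}

\parhead{Step 3: monomials that can be split.}
Call $C$ \emph{light} if $|C|=2m+1=t$ and $C$ has no heavy subset. Write $P_i=P_i^0+P_i^1$, where $P_i^1$ consists of the light monomials. If $t$ is even, then $P_i^1=0$.

We split each monomial $x_C$ of $P_i^0$ as follows. If $|C|\le2m$, we put at most $m$ of its variables on each side. Otherwise $C$ has a heavy subset $T$. We then put the new variable of $T$ and $m+1-|T|$ variables of $C\setminus T$ on one side, and the remaining $m$ variables on the other.

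In both cases, the densities on each side have product at least $p^{t/2}$. All terms that use a given variable come from sets $C$ with a common element, so their total weight is at most $1/M=p^{t/2}/D$. Hence $P_i^0$ is $D$-spread, and~\eqref{eq:upper} gives $\E[\tilde b_iP_i^0]\le16\sigma$.

\parhead{Step 4: Cauchy--Schwarz for the light monomials.}
Let $t=2m+1$. Choose an element $u(C)$ of each light set $C$. For $u\in[n]$, define
\[
G_{i,u}(x)=\sum_{C:\,u(C)=u}c_{i,C}\,x_{C\setminus\{u\}},\qquad
a_{i,u}=\sum_{C:\,u(C)=u}|c_{i,C}|,\qquad
d_u=\frac1n+\frac1k\sum_ia_{i,u},
\]
where $C$ ranges over light sets. Then $a_{i,u}\le1/M$, $\sum_ua_{i,u}\le1$, $d_u\ge1/n$ and $\sum_ud_u\le2$. Set
\[
Z_u=\frac1{kd_u}\sum_{i'}\tilde b_{i'}G_{i',u}(x'),\qquad F_i=\sum_uG_{i,u}(x)\,Z_u.
\]
Since $x'=x$ on our assignments, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\frac1k\sum_i\E[\tilde b_iP_i^1]=\E\sum_ud_ux_uZ_u\le\Bigl(2\,\E\sum_ud_uZ_u^2\Bigr)^{1/2}=\Bigl(\frac2k\sum_i\E[\tilde b_iF_i]\Bigr)^{1/2}.
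\end{equation}

We now show that $F_i$ is $D'$-spread. Expand it as a sum over triples $(C,i',C')$ with $u(C)=u(C')=u$. Because $\tilde b_{i'}=\frac12b_{i'}-\frac12\bar b_{i'}$, each triple gives two terms, of total weight at most $|c_{i,C}\,c_{i',C'}|/(kd_u)$. For a fixed $C$ these weights sum to at most $|c_{i,C}|$, so the total weight is at most $1$. Give each side $m$ of the variables $x_j$ and $m$ of the variables $x'_j$. Put $b_{i'}$, if it occurs, on the left side.

Let $T$ be a nonempty subset of a side. Let $T_1,T_2\subseteq[n]$ index its $x$-variables and its $x'$-variables, so that $|T_1|,|T_2|\le m$. Since $p_T\ge p_0\,p^{|T_1|+|T_2|}$, it is enough to prove that
\[
W(T)\le4^tp^{|T_1|+|T_2|}/D.
\]
Recall that $1/M=p^{m+\frac12}/D$ and $m\ge1$. There are four cases.
\begin{enumerate}[(1)]
\item $T_1\ne\emptyset$ and $T_2=\emptyset$. Then $W(T)\le\sum_{C\supseteq T_1}|c_{i,C}|\le1/M\le p^m/D$.

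\item $T_1\ne\emptyset$ and $T_2\ne\emptyset$. Fix $C\supseteq T_1$, and let $u=u(C)$. If some $C'$ contributes, then $T_2\cup\{u\}$ is a subset of a light set and has size $|T_2|+1\le m+1$. It is not heavy, so $w(T_2\cup\{u\})/d_u\le4^tp^{|T_2|-\frac12}$. Summing over $C$ gives
\[
W(T)\le4^tp^{|T_2|-\frac12}/M=4^tp^{m+|T_2|}/D.
\]

\item $T_1=\emptyset$ and $T_2\ne\emptyset$. We sum over $C$ first and use $a_{i,u}/d_u\le n/M$. The set $T_2$ is contained in a light set, so it is not heavy. Hence
\[
W(T)\le\frac nM\,w(T_2)\le4^tp^{|T_2|-\frac32}/M=4^tp^{|T_2|+m-1}/D.
\]

\item $T_1=T_2=\emptyset$. Then $T$ is a single variable $b_{i'}$. Since $k\ge np$,
\[
W(T)\le\sum_u\frac{a_{i,u}\,a_{i',u}}{kd_u}\le\frac n{Mk}\le\frac1{Mp}\le\frac1D.
\]
\end{enumerate}
Thus $F_i$ is $D'$-spread. By~\eqref{eq:upper}, the right side of~\eqref{eq:CS} is at most $\sqrt{32\sigma}$.

\parhead{Step 5: finishing the proof.}
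Combining~\eqref{eq:lower} with Steps 3 and 4, we obtain
\[
\frac\eta8\le16\sigma+\sqrt{32\sigma}<0.06\,\eta,
\]
which is a contradiction.
\end{proof}

\subsection{Approximate eigenvectors: proof of Lemma~\ref{lem:eigen}}\label{sec:eigen}

For disjoint $L,R\subseteq V$, let $A_{L,R}$ be the weighted Kikuchi matrix, indexed by subsets of $V$, with entries
\[
A_{L,R}(S,S')=\one[S\setminus S'=L,\ S'\setminus S=R]\prod_{v\in L\cup R}\bigl(p_v(1-p_v)\bigr)^{-1/2}.
\]
Then $A_{L,R}^\top=A_{R,L}$. Row $S$ is nonzero only if $L\subseteq S$ and $R\cap S=\emptyset$. In that case its only nonzero entry is at $S'=(S\setminus L)\cup R$, and
\[
\frac{\mu(S')}{\mu(S)}=\prod_{v\in L}\frac{1-p_v}{p_v}\prod_{v\in R}\frac{p_v}{1-p_v}.
\]
Consequently,
\[
(A_{L,R}\,z_y)(S)=y_Ly_R\,X_{L,R}(S)\,z_y(S),\qquad\text{where }
X_{L,R}(S)=\frac{\one[L\subseteq S,\ R\cap S=\emptyset]}{p_L\prod_{v\in R}(1-p_v)}.
\]
Under $\mu$, each $X_{L,R}$ has mean $1$. The matrix $A_1=\sum_\tau c_\tau A_{L_\tau,R_\tau}$ therefore satisfies
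\[
\norm{A_1z_y-F(y)z_y}_2^2=\mathrm{Var}_\mu\Bigl(\sum_\tau c_\tau\,y_{L_\tau}y_{R_\tau}X_{L_\tau,R_\tau}\Bigr).
\]

Two terms with no common variable are independent. For any two terms we have $0\le\E[X_{L,R}X_{L',R'}]\le2^t/p_{L\cap L'}$, so the covariance of $X_{L,R}$ and $X_{L',R'}$ is at most $2^t/p_{L\cap L'}$ in absolute value. Fix a term with sides $L,R$, and sum over the terms $\tau'$ that share a variable with it. Separating the cases $L\cap L_{\tau'}\ne\emptyset$ and $L\cap L_{\tau'}=\emptyset$ gives
\[
\sum_{\tau'}\frac{|c_{\tau'}|}{p_{L\cap L_{\tau'}}}\le\sum_{\emptyset\ne T\subseteq L}\frac{W(T)}{p_T}+\sum_{v\in L\cup R}W(\{v\})\le\frac{2^t+2t}D\le\frac{2^{t+1}}D.
\]
Since $\sum_\tau|c_\tau|\le1$, the variance is at most $2^{2t+1}/D$. Exchanging the two sides of every term gives the same bound for $A_1^\top$. By the triangle inequality, $A=\frac12(A_1+A_1^\top)$ has the required property. \qed

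\subsection{Finding a regular subcode: proof of Lemma~\ref{lem:subcode}}\label{sec:subcode}

For a nonempty set $B\subseteq\Fits^k$, let $\Sigma_B=\E_{b\in B}\,z_bz_b^\top$. Choose $B$ to maximize
\[
\ln|B|-100\,\Ent(\Sigma_B).
\]
Comparison with the whole cube shows that $\ln|B|\ge k\ln2-k/3\ge\frac k2\ln2$.

Let $B'\subseteq B$ have relative size $\pi\in(0,1)$. By maximality, $\Ent(\Sigma_B)-\Ent(\Sigma_{B'})\le\frac1{100}\ln\frac1\pi$. The same holds for $B\setminus B'$ with $1-\pi$ in place of $\pi$. By Fact~\ref{fact:entropy}(2), every orthogonal projection $\Pi$ satisfies
\begin{equation}\label{eq:regular}
\KL\bigl(\tr\Pi\Sigma_{B'}\,\|\,\tr\Pi\Sigma_B\bigr)\le\frac{h(\pi)}{100\,\pi}\le\frac{\ln(e/\pi)}{100}.
\end{equation}

Now let $A,F,\sigma$ be as in the statement. Subtracting $F_0$ from $F$ and $F_0I$ from $A$, we may assume that $F_0=0$. Let $\pi(\lambda)=\Pr_{b\in B}[F(b)>\lambda\sigma]$, which is at most $\frac12$ for $\lambda\ge0$. We claim that
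\begin{equation}\label{eq:recursion}
\pi(3\lambda)\le\frac{\pi(\lambda)+\lambda^{-2}}{50}\qquad\text{for all }\lambda\ge3.
\end{equation}

To see this, let $B'=\{b\in B:F(b)>3\lambda\sigma\}$, which we may assume is nonempty. Let $\Pi$ project onto the eigenspaces of $A$ with eigenvalue above $2\lambda\sigma$. Since $\norm{(A-F(b)I)z_b}_2\le\sigma$, the vector $z_b$ has squared norm at most $\lambda^{-2}$ on the eigenspaces whose eigenvalue is at distance at least $\lambda\sigma$ from $F(b)$. Therefore
\[
\alpha':=\tr\Pi\Sigma_{B'}\ge1-\lambda^{-2}\ge\tfrac89,\qquad
\alpha:=\tr\Pi\Sigma_B\le\pi(\lambda)+\lambda^{-2}\le\tfrac{11}{18}.
\]
Using $h(\frac89)<0.35$ and $\ln\frac1\alpha>0.49$, we get
\[
\KL(\alpha'\|\alpha)\ge\tfrac89\ln\tfrac1\alpha-h(\tfrac89)\ge\tfrac1{20}\ln\tfrac e\alpha.
\]
Together with~\eqref{eq:regular}, this gives $\pi(3\lambda)\le e^{-4}\alpha^5\le\alpha/50$, which proves~\eqref{eq:recursion}.

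Starting from $\pi(3)\le\frac12$, induction gives $\pi(3^j)\le5\cdot9^{-j}$ for all $j\ge1$. Hence
\[
\E\max\{F,0\}=\sigma\int_0^\infty\pi(\lambda)\,d\lambda\le\sigma\Bigl(3+\sum_{j\ge1}2\cdot3^j\cdot5\cdot9^{-j}\Bigr)=8\sigma.
\]
The same argument applies to $-F$ and $-A$, so $\E|F|\le16\sigma$. \qed

\end{document}
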